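\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\title{Closed geodesics in almost every direction of a dilation surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed dilation surface having a singularity of non-trivial dilation multiplier is Morse--Smale in almost every direction. On an arbitrary closed dilation surface, almost every direction is Morse--Smale or minimal. The proof combines a recurrence theorem for a random walk on the $SL(2,\RR)$-orbit with an estimate for the Dirichlet energy of the linear holonomy.
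\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Boulanger, Ghazouani and Tahar \cite{BGT} proved that the directions of closed geodesics of a closed dilation surface are dense. This article is about the measure of this set of directions and the dynamics it carries.

A directional foliation $\FF_\theta$ is \textbf{Morse--Smale} if it has no saddle connection, it has finitely many closed leaves, all hyperbolic, and every half-leaf that does not end at a singularity converges to one of them. It is \textbf{minimal} if every such half-leaf is dense. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\Sigma$ be a closed dilation surface with at least one singularity whose dilation multiplier is not $1$. Then $\FF_\theta$ is Morse--Smale for almost every $\theta$. In particular, the directions covered by dilation cylinders form an open subset of full measure of $\mathbb{RP}^1$.
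\end{thm}

Without any hypothesis on the singularities, we obtain the following.

\begin{thm}\label{thm:general}
Let $\Sigma$ be a closed dilation surface.
\begin{enumerate}
\item For almost every $\theta$, the foliation $\FF_\theta$ is Morse--Smale or minimal.
\item Suppose that $\Sigma$ is not a translation surface and that its minimal directions have positive measure. Then $\Sigma$ has genus at least two, and the closure of its $SL(2,\RR)$-orbit contains a surface $\Sigma'$ which is not a translation surface and has only flat cylinders. Moreover, the Hodge norm of the linear holonomy is constant along the orbit of $\Sigma'$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} has a one-dimensional counterpart. Let $T$ be an orientation-preserving affine interval exchange of $\RR/\ZZ$, locally affine outside a non-empty finite set $B$. Define a permutation $\pi$ of $B$ by $T(\pi(b)^+)=T(b^-)$. The \textbf{multiplier} of a cycle of $\pi$ is the product of the ratios $T'(b^+)/T'(b^-)$ along it.

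\begin{cor}\label{cor:AIET}
If some cycle has multiplier different from $1$, then for almost every $t$ the map $x\mapsto T(x)+t$ has finitely many periodic orbits, all hyperbolic, and every orbit avoiding $B$ converges to one of them. In particular, if $T$ is any piecewise affine circle homeomorphism other than a rotation, then $T+t$ has rational rotation number for almost every $t$.
\end{cor}

\subsection{Earlier work}
Ghazouani asked whether every dilation surface that is not a translation surface is Morse--Smale in almost every direction \cite[Question 3]{Gh1}, and conjectured that this is so \cite{Gh2}. Theorems~\ref{thm:main} and~\ref{thm:general} prove this in genus one, and in every genus when some multiplier is non-trivial. He also conjectured that almost every piecewise affine circle homeomorphism is Morse--Smale, and proved it for two break points \cite{Gh1}. Corollary~\ref{cor:AIET} and Fubini's theorem give it for any number of break points.

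The full measure statements we know of concern special families: tori with two singularities \cite{Gh1}, the surface studied in \cite{BFG}, and one-holed tori \cite{HW}. See \cite{KV} for smooth circle maps with one break. On the topological side, Liousse \cite{Li} proved that Morse--Smale foliations are generic among transversely affine ones. Tahar \cite{Ta} proved that they are open and dense among the directions covered by a dilation cylinder, and among all directions if there is a horizon saddle connection. The theorem of \cite{BGT} does not say whether the cylinders it produces are flat.

\subsection{Strategy of proof}
We identify the orbit of $\Sigma$, up to rotations, with the unit disk, and run a random walk on it. The walk converges to a uniformly distributed direction.
\begin{enumerate}
\item A density point argument excludes Cantor minimal sets in almost every direction.
\item If the limit direction carries no hyperbolic closed leaf, the walk spends most of its time in a compact part of the moduli space.
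\item If a multiplier is non-trivial, this forces a harmonic function to tend to $-\infty$ along the walk, which has probability zero.
\end{enumerate}

Several ideas come from elsewhere. Ghazouani \cite{Gh1} used the largest angle of a cylinder to detect density points. Step (2) is modelled on the non-divergence arguments of \cite{KMS,EM}. Its geometric part adapts the cycles of short and long sides of \cite[Section 7]{BGT}, and Lemma~\ref{lem:inj} is a quantitative relative of \cite[Lemma 3.3]{Ta}. Step (3) is inspired by Forni's study of the Hodge norm on Teichm\"uller disks \cite{Fo} and by Kotani theory \cite{Ko}.

\subsection{What remains open}
We do not prove Ghazouani's conjecture for surfaces of genus at least two whose multipliers all equal $1$. For these, our results complement the density theorem of \cite{BGT} and do not replace it. However, Theorem~\ref{thm:general} shows that in each genus the conjecture is \emph{equivalent} to the following problem from \cite{BGT}, which asks for a single cylinder.

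\begin{problem}
Does every closed dilation surface that is not a translation surface contain a dilation cylinder?
\end{problem}

\section{Dilation surfaces}

\subsection{Generalities}
We use the definitions of \cite[Section 2]{BGT}. The surface $\Sigma$ is closed and connected, of genus $g$, with a non-empty singular set $S$. A point $p\in S$ has angle $2\pi k_p$ and multiplier $\lambda_p$. The logarithm of the linear holonomy is a class $\rho\in H^1(\Sigma\setminus S;\RR)$, which vanishes exactly for translation surfaces.

An \textbf{immersion} is a map from a planar open set to $\Sigma\setminus S$ which reads $z\mapsto az+b$, $a>0$, in charts. Two immersions of a connected set that agree on an open subset are equal.

Every closed geodesic lies in a maximal cylinder bounded by saddle connections. A flat cylinder is covered by a strip, and its modulus is its height divided by its circumference. A dilation cylinder is the quotient of an infinite sector of angle $\vartheta$ by a homothety of ratio $\lambda$, and its modulus is $\vartheta/|\log\lambda|$. Its closed geodesics are called hyperbolic. Each direction contains finitely many hyperbolic closed geodesics \cite[Lemma 3.2]{Ta}.

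We will use the following theorem of Veech; see \cite[Appendix]{DFG} and \cite[Sections 2 and 3]{BGT}.

\begin{thm}\label{thm:Veech}
The surface $\Sigma$ can be triangulated by saddle connections if and only if it has no dilation cylinder of angle at least $\pi$. In that case every immersion of a disk extends continuously to the closed disk, and $\Sigma$ has a Delaunay triangulation, that is, one whose triangles are inscribed in immersed disks.
\end{thm}

Any $\Sigma$ becomes triangulable after marking finitely many points. In the rest of this section and in the next one, $\Sigma$ is triangulable.

\subsection{The orbit as a disk}
For $\tau$ in the unit disk $\DD$, put $z_\tau=z-\tau\bar z$. Let $\Sigma_\tau$ be obtained by composing the charts with $z\mapsto z_\tau$. Up to rotations, these surfaces form the $SL(2,\RR)$-orbit of $\Sigma$. We identify the direction of $z$ with $z/\bar z\in\partial\DD$. Harmonic measure seen from $\tau$ is then the normalized angular measure of $\Sigma_\tau$.

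For $z\neq0$, the function $\tau\mapsto\log|z_\tau|$ is harmonic and $1$-Lipschitz for the hyperbolic metric. If $\tau'=(\tau+\mu)/(1+\bar\tau\mu)$, then
\begin{equation}\label{eq:base}
z_{\tau'}=(z_\tau)_\mu/(1+\bar\tau\mu).
\end{equation}
So a change of base point modifies all these functions by the same harmonic function.

\subsection{Radii and fans}
Fix polar coordinates $te^{i\varphi}$, $\varphi\in\RR$, on the universal cover of a punctured neighbourhood of $p\in S$. The deck group is generated by $(t,\varphi)\mapsto(\lambda_pt,\varphi+2\pi k_p)$. Let $L_p(\varphi)\in(0,\infty]$ be the developed length of the maximal trajectory leaving $p$ at angle $\varphi$. These trajectories define a locally affine map $\exp_p$ on $\{t<L_p(\varphi)\}$. For a bounded interval $I$, put
\[
\rad_\tau(p,I)=\inf_{\varphi\in I}L_p(\varphi)\,|(e^{i\varphi})_\tau| .
\]
If $I$ has length at least $\pi$, it contains the angle of an edge of a triangulation. Then $\log\rad_\tau(p,I)$ is finite, and it is a superharmonic, $1$-Lipschitz function of $\tau$.

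Put $r_p(\tau)=\rad_\tau(p,[0,2\pi k_p])$. Let $R_p(\tau)$ be the supremum of $|v_\tau|$ over those $v$, with angle in $[0,2\pi k_p]$, for which the open disk of $\Sigma_\tau$ centred at $v$ with $0$ on its boundary lies in the domain of $\exp_p$. It is finite, since this domain contains no half-plane bounded by a line through $0$.

We say that a function has \textbf{bounded increments} if its oscillation on hyperbolic balls of radius $1$ is uniformly bounded. This holds for $\log R_p$. Indeed, an ellipse of bounded eccentricity contains a disk of comparable size tangent at any given boundary point, and a deck transformation changes lengths by the fixed factor $\lambda_p$.

\begin{defn}
A \textbf{fan} is a pair $c=(s,j)$, where $s$ is an oriented saddle connection leaving some $p$ at an angle $\psi$, and $1\le j\le 2k_p$ is an integer. Its \textbf{radius} is $\rad_\tau(p,(\psi-j\pi,\psi))$. We denote by $G_c(\tau)$ the logarithm of the ratio of this radius to $|s_\tau|$.
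\end{defn}

The function $G_c$ is superharmonic and $2$-Lipschitz, and does not depend on the choice of coordinates.

\begin{lem}\label{lem:count}
There is an integer $N$ such that, for each $\tau$, at most $N$ fans satisfy $G_c(\tau)>1$.
\end{lem}

\begin{proof}
If $G_{(s,j)}(\tau)>1$, there is an immersed half-disk of radius $2|s_\tau|$ on the right of $s$, centred at its origin. Suppose that two such saddle connections cross, and develop them from the crossing point. The shorter one has an endpoint in the half-disk of the longer one, which is impossible. Finally, at most $6g-6+3|S|$ saddle connections can have pairwise disjoint interiors.
\end{proof}

\section{A random walk on the orbit}

Let $X_0=0$, and let $X_{n+1}$ be uniformly distributed on the hyperbolic circle of radius $1$ about $X_n$. Harmonic functions of $X_n$ are martingales. Hence $X_n$ converges almost surely to a point $X_\infty\in\partial\DD$, whose law given $X_0,\dots,X_n$ is harmonic measure seen from $X_n$.

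Let $E$ be the closed set of directions with no hyperbolic closed leaf. Let $\Theta(\tau)$ be the supremum of the angles of the dilation cylinders of $\Sigma_\tau$, or $0$ if there are none. Seen from $\tau$, the complement of $E$ has harmonic measure at least $\Theta(\tau)/\pi$. L\'evy's zero--one law therefore gives
\begin{equation}\label{eq:levy}
\Theta(X_n)\to0\quad\text{almost surely on }\{X_\infty\in E\}.
\end{equation}

Let $A$ be the transition operator of the walk, and put $\delta_mF=F-A^mF$. If $F$ is superharmonic, then $\delta_mF$ is non-negative and non-decreasing in $m$.

\begin{lem}\label{lem:LLN}
If $F$ has bounded increments, then for each $m$, almost surely,
\[
\sum_{k<n}\delta_mF(X_k)=-mF(X_n)+o(n).
\]
\end{lem}

\begin{proof}
Each $F_i=A^iF$ differs from $F$ by a bounded function. The martingale $F_i(X_n)+\sum_{k<n}(F_i-F_{i+1})(X_k)$ has bounded increments, so it is almost surely $o(n)$. Sum over $0\le i<m$.
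\end{proof}

We write $a\ll b$ for sequences such that $a_n/b_n\to0$.

\begin{lem}\label{lem:frozen}
Let $F_n(\tau)=\log\rad_\tau(p,I_n)$, where $I_n$ has length at least $\pi$. Suppose that $\delta_mF_n(\tau_n)\to0$ for every $m$. Measure angles and lengths in $\Sigma_{\tau_n}$, and suppose that all the $I_n$ contain a fixed open interval $I$. Then, along a subsequence, there is an open interval $I'\subset I$ with $\rad(p,I')\gg\rad(p,I_n)$.
\end{lem}

\begin{proof}
By \eqref{eq:base}, we may take $\Sigma_{\tau_n}$ as base point and rescale so that $F_n(0)=0$. Along a subsequence, some vectors $L_p(\varphi_n)e^{i\varphi_n}$ with $\varphi_n\in I_n$ converge to a unit vector $v$. Choose $I'$ whose closure contains no direction parallel to $v$.

If the conclusion fails, the angles in $I'$ give in the same way a limit vector $v'\neq0$ not parallel to $v$. Then, locally uniformly,
\[
\limsup F_n(\tau)\le\min(\log|v_\tau|,\log|v'_\tau|).
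\]
The first function is harmonic, vanishes at $0$, and exceeds the second on a non-empty open set. For large $m$, the law of $X_m$ charges this set. Thus $\limsup A^mF_n(0)<0$, a contradiction.
\end{proof}

\begin{defn}
For an integer $J\ge1$, a point $\tau$ is \textbf{$J$-thick} if $\Sigma_\tau$ has a Delaunay triangulation with all angles at least $1/J$, and if for every $p\in S$
\[
R_p(\tau)\le Jr_p(\tau)\qquad\text{and}\qquad(\delta_J\log r_p)(\tau)\ge1/J .
\]
\end{defn}

\section{Overview of the proofs}

The theorems follow from three propositions, proved in Sections~\ref{sec:cantor}, \ref{sec:rec} and~\ref{sec:energy} respectively.

\begin{prop}\label{prop:cantor}
On any closed dilation surface, almost every directional foliation is Morse--Smale or minimal.
\end{prop}

\begin{prop}\label{prop:rec}
Let $\Sigma$ be triangulable and $\epsilon>0$. There is $J$ such that, almost surely on $\{X_\infty\in E\}$, the set of $n$ for which $X_n$ is $J$-thick has lower density at least $1-\epsilon$.
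\end{prop}

\begin{prop}\label{prop:energy}
Let $\Sigma$ be triangulable. Put $b_p=(\log\lambda_p)/2\pi$ and $c_p=2\pi k_pb_p^2/(k_p^2+b_p^2)$. There is a harmonic function $H$ on $\DD$ such that
\[
H\le U:=\sum_{p\in S}\Bigl(c_p\log r_p+2\pi k_p\log\frac{R_p}{r_p}\Bigr).
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Minimal directions belong to $E$. By Proposition~\ref{prop:cantor}, it suffices to show that $E$ has measure zero. This is clear if there is a cylinder of angle at least $\pi$, so we assume that $\Sigma$ is triangulable. The next two estimates hold almost surely on $\{X_\infty\in E\}$.

Apply Proposition~\ref{prop:rec} with $\epsilon=1/2$. Since $\delta_J\log r_p\ge0$ everywhere, Lemma~\ref{lem:LLN} gives
\[
\log r_p(X_n)\le-\frac{n}{2J^2}+o(n).
\]
Now apply Proposition~\ref{prop:rec} with an arbitrary rational $\epsilon>0$. For large $n$, there is a thick time between $(1-2\epsilon)n$ and $n$. As $\log(R_p/r_p)$ has bounded increments, we obtain
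\[
\log(R_p/r_p)(X_n)\le o(n).
\]
All the $c_p$ are non-negative and one of them is positive. Hence $U(X_n)\to-\infty$, and so $H(X_n)\to-\infty$.

On the other hand, stop the martingale $H(X_n)$ when $U(X_n)$ first exceeds an integer $M$. Since $U$ has bounded increments, the stopped martingale is bounded above, and it has a finite limit almost surely. So $H(X_n)$ has a finite limit almost surely on $\{\sup_nU(X_n)<\infty\}$. Therefore $\{X_\infty\in E\}$ has probability zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Part (1) is Proposition~\ref{prop:cantor}. In part (2), $E$ has positive measure, so $\Sigma$ is triangulable. By Theorem~\ref{thm:main} all multipliers equal $1$, and $\rho$ is a non-zero class in $H^1(\Sigma;\RR)$.

Suppose that $g=1$. All angles then equal $2\pi$, so $\Sigma$ is a complex affine torus $\CC/\Lambda$ with developing map $e^{cw}$, $c\ne0$. The lattice $c\Lambda$ lies in $\RR+2\pi i\ZZ$, so it contains a non-zero real number. The lines $\im(cw)=\mathrm{const}$ give hyperbolic closed geodesics in every direction, a contradiction. Thus $g\geq2$.

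Choose a real symplectic basis $(A_j,B_j)$ of homology with $\rho(A_j)=0$ and $\rho(B_j)=\delta_{1j}$. The Riemann surfaces $\Sigma_\tau$ form a holomorphic family (see Section~\ref{sec:energy}). So the imaginary part $Y(\tau)$ of the period matrix is harmonic and positive definite. By the bilinear relations, the Hodge norm satisfies $\|\rho\|_\tau^2=(Y^{-1})_{11}$. Hence
\[
h(\tau):=\|\rho\|_\tau^{-2}=\min\{a^{T}Y(\tau)a: a\in\RR^g,\ a_1=1\}
\]
is positive and superharmonic, and $h(X_n)$ has a finite limit almost surely. By the conditional dominated convergence theorem (Hunt's lemma), almost surely and for every $m$,
\begin{equation}\label{eq:hunt}
\mathbb{E}\bigl[\min(1,|h(X_{n+m})-h(X_n)|)\bigm|X_0,\dots,X_n\bigr]\to0 .
\end{equation}

Fix a path with $X_\infty\in E$ for which these properties, \eqref{eq:levy} and Proposition~\ref{prop:rec} hold. Along a subsequence of $J$-thick times, the Delaunay triangulations have the same gluing pattern, and their triangles converge up to dilation. The limit triangles form a dilation surface $\Sigma'$. A dilation cylinder of $\Sigma'$ would persist in nearby surfaces with angle bounded below, contradicting \eqref{eq:levy}. So all cylinders of $\Sigma'$ are flat.

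Linear holonomies and conformal structures converge along the subsequence. Hence the Hodge norms converge, locally uniformly on the disks centred at the $X_n$. Since $h(X_n)$ is bounded, the linear holonomy of $\Sigma'$ is not trivial. By \eqref{eq:hunt}, its Hodge norm is constant on every ball of the disk of $\Sigma'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AIET}]
In the cylinder $\RR/\ZZ\times[0,1]$, glue $(x,1)$ to $(T(x),0)$. The singularities of the resulting dilation surface correspond to the cycles of $\pi$, with the same multipliers up to inversion. In the direction $(t,1)$, the first return map to the top circle is $T+t$, so Theorem~\ref{thm:main} applies. If $T$ is a homeomorphism, then $\pi$ is the identity, and any break point is a cycle of non-trivial multiplier.
\end{proof}

\section{Cantor minimal sets (Proof of Proposition~\ref{prop:cantor})}\label{sec:cantor}

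Mark extra points if necessary, and fix a triangulation. For each $W$ in a countable basis of open sets of $\Sigma\setminus S$, let $E_W$ be the closed set of oriented directions in which no trajectory starting in $W$ hits a singularity. We discard the directions of saddle connections. We also discard those which, with either orientation, belong to some $E_W$ without being a density point of it. The discarded set has measure zero. Fix a remaining direction $\theta$. All its closed leaves are hyperbolic.

Call a closed subset of $\Sigma$ \emph{invariant} if it contains a regular point and contains the leaf through each of its regular points. Every invariant set meets a fixed compact subset of $\Sigma\setminus S$, so it contains a minimal invariant set. The limit set of a half-leaf that does not end at a singularity is invariant.

\begin{lem}
A minimal invariant set $Z$ is a closed leaf or the whole of $\Sigma$.
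\end{lem}

\begin{proof}
Suppose not. Then $Z$ contains no closed leaf. The interior of some edge $e_0$ meets both $Z$ and its complement; otherwise $Z$ would spread from triangle to triangle and fill $\Sigma$. Choose a point $a\in Z$ interior to $e_0$ which is an endpoint of an interval of $e_0\setminus Z$. One of the half-leaves from $a$, say $\gamma$, does not end at a singularity. Its limit set is $Z$.

Develop the triangles crossed by $\gamma$ and apply a linear map, so that $a=0$, $\gamma$ runs up the vertical axis, $e_0$ is horizontal, and the interval $(0,w_0)\subset e_0$ avoids $Z$. Let $e_0,e_1,\dots$ be the successive edges crossed by $\gamma$. Let $-x_j<0<x'_j$ be the abscissae of their endpoints.

\emph{The right side.} Suppose that $x'_j<\min(w_0,x'_0,\dots,x'_{j-1})$. Then the part of $e_j$ to the right of $\gamma$ is reached by leaves from $(0,w_0)$. So $\gamma$ crosses $e_j$ at the rightmost point of $Z$ in the interior of that edge. There are finitely many such points in $\Sigma$ and $\gamma$ is not closed, so this happens finitely often. Hence there is $w\in(0,w_0)$ with $x_j'>w$ for all $j$. The leaves starting from $(0,w)$ follow $\gamma$ forever and never hit a singularity.

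\emph{The left side.} The half-leaf $\gamma$ returns to $e_0$ at points $-\epsilon_i\to0$, with $\epsilon_i>0$. The corresponding return maps have the form $x\mapsto-\epsilon_i+\mu_ix$. The image of $(0,w)$ avoids $a$, so $\mu_i\le\epsilon_i/w\to0$. The developed copies of $e_0$ are enlarged by the factors $1/\mu_i$, so $\gamma$ has infinite developed length.

If $\inf x_j>0$, the return maps are all defined on some interval $[-\eta,0]$, and for large $i$ they contract it into itself. Then $\gamma$ converges to a closed leaf, which is excluded. Thus $\inf x_j=0$.

\emph{Conclusion.} Consider the indices $j$ at which $x_j$ reaches a new minimum, and let $(-x_j,y_j)$ be the left endpoint of $e_j$. The edges have finitely many slopes, so $y_j\to\infty$. All of $e_0,\dots,e_j$ span the abscissae $[-x_j,w]$. Therefore the segment from any point of $(0,w)\subset e_0$ to $(-x_j,y_j)$ is a trajectory ending at a singularity.

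Choose $W$ in the union of the leaves through $(0,w)$, close to $e_0$, and containing a segment $[w_1,w_2]\subset(0,w)$. The direction of $\gamma$ belongs to $E_W$. The directions of the vectors $(-t,1)$ with
\[
\frac{w_1+x_j}{y_j}\le t\le\frac{w_2+x_j}{y_j}
\]
do not. Since $x_j\to0$ and $y_j\to\infty$, the direction of $\gamma$ is not a density point of $E_W$. This contradicts the choice of $\theta$.
\end{proof}

If $\Sigma$ is a minimal invariant set, then $\FF_\theta$ is minimal. Otherwise, every half-leaf not ending at a singularity accumulates on a hyperbolic closed leaf, and hence converges to it. There are finitely many such leaves, so $\FF_\theta$ is Morse--Smale. \qed

\section{Recurrence (Proof of Proposition~\ref{prop:rec})}\label{sec:rec}

\begin{defn}
A sequence $(\tau_n)$ is \textbf{tame} if:
\begin{itemize}
\item[(T1)] $\Theta(\tau_n)\to0$;
\item[(T2)] whenever fans $c_n$ satisfy $G_{c_n}(\tau_n)\to\infty$ along a subsequence, we have $\delta_mG_{c_n}(\tau_n)\to0$ along that subsequence for every $m$.
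\end{itemize}
\end{defn}

\begin{prop}\label{prop:tame}
For every tame sequence there is $J$ such that infinitely many of its terms are $J$-thick.
\end{prop}

\subsection{Reduction to tame sequences}
We first deduce Proposition~\ref{prop:rec}. Fix $m\ge1$ and $\eta>0$. Let $\chi$ be the $C^1$ convex function that vanishes on $(-\infty,1+2m]$ and has derivative $\min(1,\eta(x-1-2m))$ afterwards. Put $B=1+2m+1/\eta$ and
\[
D=\sum_c\chi(G_c),
\]
where the sum runs over all fans. By Lemma~\ref{lem:count}, $D$ is non-negative and Lipschitz.

Only the at most $N$ fans with $G_c(\tau)>1$ contribute to $\delta_mD(\tau)$. For each of them, Taylor's formula gives $\delta_m\chi(G_c)\ge\chi'(G_c)\,\delta_mG_c-2m^2\eta$. Since $\delta_mG_c\geq0$, we get
\[
\delta_mD(\tau)\ge\sum_{c:\ G_c(\tau)\ge B}\delta_mG_c(\tau)-2Nm^2\eta .
\]
By Lemma~\ref{lem:LLN}, the Ces\`aro means of $\delta_mD(X_n)$ almost surely have non-positive upper limit. Choose $\eta$ with $2Nm^3\eta=\epsilon2^{-m}$, and call $B_m$ the corresponding value of $B$. Then, almost surely, the property
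\begin{equation}\tag{$P_m$}
G_c(\tau)\ge B_m\ \Longrightarrow\ \delta_mG_c(\tau)\le1/m\qquad\text{for every fan }c
\end{equation}
fails at $\tau=X_n$ only for a set of $n$ of upper density at most $\epsilon2^{-m}$.

Let $K_J$ be the set of $\tau$ satisfying $\Theta(\tau)\le1/J$ and $(P_1),\dots,(P_J)$. By \eqref{eq:levy}, almost surely on $\{X_\infty\in E\}$, the walk visits each $K_J$ with lower density at least $1-\epsilon$.

It remains to see that, for some $J$, all points of $K_J$ are $J$-thick. Otherwise, choose for every $J$ a point $\tau_J\in K_J$ that is not $J$-thick. This sequence is tame, because $\delta_mG_c$ is non-decreasing in $m$. As $J_0$-thick points are $J$-thick for $J\ge J_0$, this contradicts Proposition~\ref{prop:tame}. \qed

\subsection{Sectors in a tame sequence}
In the rest of this section $(\tau_n)$ is tame, and lengths and angles are those of $\Sigma_n=\Sigma_{\tau_n}$. We pass to subsequences freely and usually omit the index $n$.

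The \textbf{sector} with apex $q$, directions $I$ and radius $R$ is $\{q+te^{i\varphi}:0<t<R,\ \varphi\in I\}$. Here $I$ is an open interval of length less than $\pi$, independent of $n$. An immersed sector has a \textbf{singular apex} if it is the restriction of some $\exp_p$, up to translation. The length of a saddle connection leaving such an apex is measured at an angle within bounded distance of $I$. It is well defined up to a bounded factor, since the multipliers do not depend on $n$.

\begin{lem}\label{lem:moduli}
The moduli of the cylinders of the $\Sigma_n$ are bounded.
\end{lem}

\begin{proof}
Consider maximal cylinders whose moduli tend to infinity. By (T1), each is covered by a strip or by an infinite sector whose angle tends to $0$. Let $s$ be a boundary saddle connection with the cylinder on its right. Let $q$ be its origin, and $w$ the distance from $q$ to the opposite boundary line.

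Within distance $10w$ of $q$, the generator of the deck group moves points by $o(w)$. Thus $|s|\ll w$, and the singularities are $o(w)$-dense in this part of the opposite line. So the fan $c=(s,1)$ has radius between $w$ and $2w$, and $G_c\to\infty$. Moreover, every fixed interval of directions within $\pi/4$ of the normal to $s$ eventually contains a trajectory from $q$ that ends at distance at most $2w$. This contradicts (T2) and Lemma~\ref{lem:frozen}.
\end{proof}

\begin{lem}\label{lem:inj}
For each $I$ there is $\epsilon>0$ such that, for large $n$, every immersion in $\Sigma_n$ of a sector with directions $I$ and radius $R$ is injective within distance $\epsilon R$ of the apex.
\end{lem}

\begin{proof}
Otherwise there are immersions $f$ of sectors $P$ with apex $0$, and points $y\ne y'$ with $f(y)=f(y')$ and $|y|,|y'|\ll R$. Near $y$ we have $f\circ h=f$, where $h(z)=y'+\lambda(z-y)$. Exchanging $y$ and $y'$ if needed, we assume $\lambda\le1$.

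Let $Q$ be the sector with apex $y$, directions $I$ and radius $R/2$. Both $Q$ and $h(Q)$ lie in $P$, so $f\circ h=f$ on $Q$. Since $f$ is locally injective, $h$ has no fixed point in $Q$. The segments $[z,h(z)]$, $z\in Q$, therefore project to closed geodesics of one cylinder. Its universal cover contains $Q$, and $h$ is a deck transformation.

The set $Q$ contains a disk of radius comparable to $R$. If $\lambda=1$, the modulus is at least a constant times $R/|y-y'|$. If $\lambda<1$, the fixed point of $h$ is at distance $d=|y-y'|/(1-\lambda)$ from $y$, and the angle of the cylinder is at least a constant times $R/(R+d)$. By (T1) we have $d\gg R$, so $\lambda\to1$, and the same bound on the modulus follows. Both cases contradict Lemma~\ref{lem:moduli}.
\end{proof}

The next lemma shows that a long sector can be widened, with finitely many obstacles.

\begin{lem}\label{lem:widen}
Let $f$ immerse a sector $P$ with singular apex $0$, directions $I$ and radius $R\gg\ell$. Let $C$ be the open cone on an interval $I'\Subset I$ whose endpoints are not directions of saddle connections of any $\Sigma_n$. Then there are $t\gg\ell$ and a finite set $V\ni0$, contained in a ball of radius $O(\ell)$ about $0$, such that:
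\begin{enumerate}
\item[(a)] two distinct points of $V$ never differ by an element of $\overline C$;
\item[(b)] the restriction of $f$ to $C\cap B(0,t)$ extends to an immersion of $\Omega=B(0,t)\setminus(V-\overline C)$, which tends to a singularity at each point of $V$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u$ be the unit vector on the axis of $C$, and choose $\ell\ll t_1\ll R$. For $|w|<t_1$, put $P_w=w+(C\cap B(0,R/2))$. There is a constant $K$ such that every point of $\overline{P_w}$ of modulus greater than $K|w|$ lies in $P$, and such that $w+\mu u\in C$ for $\mu>K|w|$.

All the $P_w$ contain $Ru/4$. Call $w$ \emph{admissible} if the germ of $f$ at this point extends to an immersion of $P_w$. By convexity, these extensions agree with each other and with $f$, and we denote them by $f$. If $w$ is admissible, so is every $v\in w+\overline C$ with $|v|<t_1$, because $P_v\subset P_w\cup P$.

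\emph{Step 1. If $v$ is admissible, then either $f$ extends to a neighbourhood of $v$, or $f(v+\mu u)$ tends to a singularity as $\mu\to0$.} Suppose that the second alternative fails. Then there are points $v_k=v+\mu_ku$, with $\mu_k\to0$, whose images tend to a regular point $x$. Take a chart onto the unit disk sending $x$ to $0$. In this chart, $f(z)=x_k+a_k(z-v_k)$ on $P_v\cap B(v_k,1/(2a_k))$, with $x_k\to0$. If $a_k\mu_k\ge1/4$ for infinitely many $k$, then $x$ has preimages in $P_v$ accumulating at $v$, contradicting Lemma~\ref{lem:inj}. So $a_k\mu_k<1/4$ for large $k$, and the formula extends $f$ near $v$.

Let $V_1$ be the set of admissible points satisfying the second alternative. It contains $0$.

\emph{Step 2. The cardinality of $V_1$ is at most $\sum k_p$.} Each $v\in V_1$ determines an outgoing separatrix of direction $u$. Suppose that $v\ne v'$ determine the same one. After exchanging them if needed, $f\circ h=f$ on $P_v$, where $h(z)=v'+\lambda(z-v)$ and $\lambda\le1$. For $z$ near $v+3Kt_1u$, both $z$ and $h(z)$ lie in $P_{v'}$, at distance $O(t_1)$ from its apex. As $h$ is not the identity, this contradicts Lemma~\ref{lem:inj}.

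\emph{Step 3.} Along a subsequence, each point of $V_1$ has modulus $O(\ell)$ or $\gg\ell$. Let $V$ consist of the points of the first kind. Choose $t\gg\ell$ negligible with respect to $t_1$ and to the moduli of the points of the second kind.

Let $v\neq v'$ belong to $V$. We cannot have $v'\in v+C$, since $f$ is an immersion there. If $v'\in v+\partial C$, then all points of $[v,v']$ are admissible, and by Steps 1 and 2 this segment contains a saddle connection. This is excluded by the choice of $C$, which proves (a).

Let $w\in\Omega$. The point $w+Ktu$ is admissible, since it lies in $C$. Let $\mu_0$ be the infimum of the $\mu\ge0$ such that $w+\mu u$ is admissible. Then $w'=w+\mu_0u$ is admissible, because $P_{w'}$ is covered by $P$ and the $P_{w+\mu u}$ with $\mu>\mu_0$.

Suppose that $\mu_0>0$. Then $f$ does not extend to a neighbourhood of the compact convex set $\overline{P_{w'}}$, so it fails to extend near some boundary point $v$. This point is not in $P$, so $|v|=O(t)$. It is admissible, so it belongs to $V_1$ by Step 1, and hence to $V$. But $w\in v-\overline C$, a contradiction.

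Thus every point of the open set $\Omega$ is admissible, and the corresponding sectors cover $\Omega$. Near $v\in V$, the set $\Omega$ is a disk with a cone removed, and $f$ coincides on it with an exponential map. This proves (b).
\end{proof}

\begin{lem}\label{lem:fan}
Let $f$ immerse a sector $P$ with singular apex $0$, directions $I$ and radius $R\gg\ell$. Suppose that a saddle connection of length $O(\ell)$ leaves the apex. Then there is a fan $(s,j)$, developed with apex at a point $q$, such that:
\begin{itemize}
\item $|q|$ and $|s|$ are $O(\ell)$, and the radius of the fan is $\gg\ell$;
\item the fan contains a sector of the same radius, with apex $q$ and directions $I'\Subset I$, whose immersion agrees with $f$ on its intersection with $P$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $\varphi_0$ and $0<\alpha<\pi/8$ with $[\varphi_0-2\alpha,\varphi_0+2\alpha]\subset I$. Put $\varphi_i=\varphi_0+i\pi/2$, and let $C_i$ be the cone on $(\varphi_i-\alpha,\varphi_i+\alpha)$. We choose $\alpha$ so that no side of these cones is parallel to a saddle connection of any $\Sigma_n$. Apply Lemma~\ref{lem:widen} with $C_0$.

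\emph{First case: $V\ne\{0\}$.} View the axis of $C_0$ as pointing upwards. By (a), the points of $V$ have distinct abscissae. Take two consecutive points $q',q$ of $V$ on a side of its upper convex hull, with $q$ on the right. By (a) again, $\overline{C_0}\setminus\{0\}$ points strictly above the line through them. Hence $\Omega$ contains the open segment $(q,q')$ and the part of $B(0,t)$ above this line. The segment from $q$ to $q'$ is therefore a saddle connection $s$, and the fan $(s,1)$ has the required properties.

\emph{Second case: $V=\{0\}$.} The exponential map of the apex is then defined up to a radius $\gg\ell$ on the angles $(\varphi_0-\pi+\alpha,\varphi_0+\pi-\alpha)$. We can therefore apply Lemma~\ref{lem:widen} with $C_1$. If again $V=\{0\}$, we apply it with $C_2$, and so on. Because of the saddle connection of length $O(\ell)$, we reach after boundedly many steps a first index $i\geq1$ for which $V\neq\{0\}$.

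At that stage, the exponential map is defined up to a radius $\gg\ell$ on $(\varphi_0-\pi+\alpha,\varphi_i+\pi/2-\alpha)$. By this and (a), the non-zero points of $V$ have arguments in $[\varphi_i+\pi/2-\alpha,\varphi_i+\pi-\alpha)$. Let $\psi$ be the smallest of these arguments, and $v$ the point of $V$ of argument $\psi$ closest to $0$. The set $V-\overline{C_i}$ avoids the open segment $(0,v)$ and all points with argument in $[\varphi_i,\psi)$. So $s=[0,v]$ is a saddle connection, and the exponential map is defined up to a radius $\gg\ell$ on $(\varphi_0-\pi+\alpha,\psi)$.

Let $j$ be the largest integer with $\psi-j\pi\ge\varphi_0-\pi+\alpha$. Then $j\ge1$ and $\psi-j\pi<\varphi_0+\alpha$. Also $j\le2k_p$, where $p$ is the apex, since otherwise the interval would contain another lift of $s$. The fan $(s,j)$ has the required properties, with $q=0$ and $I'=(\varphi_0+\alpha,\varphi_0+2\alpha)$.
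\end{proof}

\begin{lem}\label{lem:nosector}
There is no sequence of immersed sectors with singular apex and radius $\gg\ell$ such that a saddle connection of length $O(\ell)$ leaves the apex.
\end{lem}

\begin{proof}
Let $P_0$ be such a sector, with apex $q_0=0$ and directions $I_0$, and put $\ell_0=\ell$. Lemma~\ref{lem:fan} gives a fan $c_1$ with apex $q_1=O(\ell_0)$ and radius $\ell_1\gg\ell_0$, such that $G_{c_1}\to\infty$. By (T2) and Lemma~\ref{lem:frozen}, there is an immersed sector $P_1$ with singular apex $q_1$, directions $I_1\Subset I_0$ contained in the fan, and radius $\gg\ell_1$. The two immersions agree on the convex set $P_0\cap P_1$.

We can now apply the same argument to $P_1$ and $\ell_1$. Repeat it $M$ times, where $M=N\max k_p+2$. This gives fans $c_i$ of radii $\ell_i\gg\ell_{i-1}$, and sectors $P_i$ with apexes $q_i=O(\ell_{i-1})$, directions $I_i\Subset I_{i-1}$ and radii $\gg\ell_i$.

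Fix $I_*\Subset I_M$ and a large constant $K$. Let $Q_i$ be the set of points with argument in $I_*$ and modulus in $(K\ell_{i-1},2K\ell_i)$, where $\ell_{-1}=0$. Then $Q_i\subset P_i$, and only consecutive $Q_i$ overlap. So the immersions glue to an immersion $f$ of the sector with apex $0$, directions $I_*$ and radius $2K\ell_M$.

Let $u$ be a unit vector with argument in $I_*$. By Lemma~\ref{lem:count}, the $c_i$ take at most $N$ values, and each contains at most $\max k_p$ rays of direction $u$. Hence there are $1\le i<i'<M$ for which both the fans and the rays $q_i+\RR_+u$, $q_{i'}+\RR_+u$ coincide in $\Sigma_n$. The point of this ray at half the radius of the fan is well defined in $\Sigma_n$. Therefore
\[
f(q_i+\ell_iu/2)=f(q_{i'}+\ell_{i'}u/2).
\]
These two points are distinct and have modulus $\ll\ell_M$. This contradicts Lemma~\ref{lem:inj}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tame}]
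Suppose that an angle of a Delaunay triangle tends to $0$. The opposite side is then negligible with respect to the circumradius. At an endpoint of this side, the circumscribed disk contains a sector of aperture $\pi/2$ whose radius is the circumradius. Along a subsequence, this contradicts Lemma~\ref{lem:nosector}. So the angles are bounded below.

The triangles around a singularity $p$ now show that $r_p$ is comparable to the lengths of the edges at $p$. If $R_p\gg r_p$, a disk in the definition of $R_p$ contains a sector forbidden by Lemma~\ref{lem:nosector}. If $(\delta_m\log r_p)(\tau_n)\to0$ for every $m$, Lemma~\ref{lem:frozen} produces such a sector as well. So along a subsequence, for every $p$, the ratio $R_p/r_p$ is bounded and some $\delta_m\log r_p$ is bounded below by a positive constant. This subsequence is $J$-thick for large $J$.
\end{proof}

\section{The energy of the linear holonomy (Proof of Proposition~\ref{prop:energy})}\label{sec:energy}

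Put $a_p=k_p-ib_p$. Near $p$, the function $w=\exp(a_p^{-1}\log z_\tau)$ is a single-valued conformal coordinate of $\Sigma_\tau$. Here $\log z_\tau=\log z+\log(1-\tau\bar z/z)$. We have
\begin{equation}\label{eq:w}
\log|z_\tau|=k_p\log|w|+b_p\arg w,\qquad
\log|w|=\frac{k_p\log|z_\tau|-b_p\arg z_\tau}{k_p^2+b_p^2}.
\end{equation}
The charts $(\tau,z_\tau)$ and $(\tau,w)$ make $\DD\times\Sigma$ a holomorphic family of compact Riemann surfaces, in which each $\DD\times\{x\}$ is a holomorphic section.

We estimate from above and from below the energy of a closed form representing $\rho$. In this section, constants do not depend on $\tau$.

\subsection{The upper bound}
For $x\in\Sigma_\tau\setminus S$, let $\sigma(x)$ be the radius, in a local chart, of the largest immersed disk centred at $x$. This function is $1$-Lipschitz in charts, and it scales with the chart. Thus $d\log\sigma$ is a globally defined closed form. It represents $\rho$, and $|d\log\sigma|\le1/\sigma$.

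By Theorem~\ref{thm:Veech}, the largest disk has a singularity on its boundary. So every $x$ can be written $\exp_p(v)$, where $v$ has angle in $[0,2\pi k_p]$ and $\sigma(x)=|v_\tau|\le R_p(\tau)$.

There is a constant $\kappa>0$ with the following property. If $v$ has angle in $[0,2\pi k_p]$ and $|v_\tau|\le\kappa r_p(\tau)$, then the closed disk centred at $v$ through $0$ lies in the domain of $\exp_p$, except for the point $0$. This disk is then the largest one at $\exp_p(v)$, and it has exactly one singular boundary point. Hence $\exp_p(v)$ determines $p$, and determines $v$ up to a deck transformation.

Define $w_p>0$ by
\[
\log w_p=\frac{k_p}{k_p^2+b_p^2}\log r_p(\tau)-K,
\]
where $K$ is a large constant. By \eqref{eq:w} and the previous paragraph, the disks $D_p=\{|w|<w_p\}$ are embedded and disjoint, and $\sigma=|z_\tau|$ on them. Moreover, for some constant $\kappa'\in(0,\kappa)$, the disk $D_p$ contains the images of all $v$ with angle in $[0,2\pi k_p]$ and $|v_\tau|\le\kappa'r_p(\tau)$.

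Let $\xi=d\log\sigma$ outside the $D_p$, and $\xi=b_p\,d\arg w$ in $D_p$. By \eqref{eq:w}, $\xi$ is locally the differential of a Lipschitz function on $\Sigma\setminus S$, and it represents $\rho$. Let $\Sigma^\epsilon$ be the complement of the disks $\{|w|<\epsilon\}$. Integrating $1/\sigma^2$ in polar coordinates outside the $D_p$, we obtain for small $\epsilon$
\begin{equation}\label{eq:upper}
\int_{\Sigma^\epsilon}\xi\wedge*\xi\le\sum_p\Bigl(2\pi b_p^2\log\frac{w_p}{\epsilon}+2\pi k_p\log\frac{R_p}{\kappa'r_p}\Bigr)
=U(\tau)-2\pi\sum_pb_p^2\log\epsilon+K',
\end{equation}
where $K'$ is a constant.

\subsection{The lower bound}
Fix a standard system of curves $A_j,B_j$ avoiding $S$. The periods $2\pi b_p$ of $\xi$ around the singularities add up to zero. So there is a unique meromorphic form $\beta_\tau$ on $\Sigma_\tau$ with vanishing $A$-periods, holomorphic outside $S$, and with at most a simple pole of residue $-ib_p$ at each $p$. It depends holomorphically on $\tau$.

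Since $*\re\beta_\tau=\im\beta_\tau$, expanding the energy of $\xi-\re\beta_\tau$ gives
\[
\int_{\Sigma^\epsilon}\xi\wedge*\xi\ge\int_{\Sigma^\epsilon}\zeta\wedge\im\beta_\tau,\qquad\text{where }\zeta=2\xi-\re\beta_\tau .
\]
The closed form $\zeta$ has period $2\rho(A_j)$ along $A_j$ and period $2\pi b_p$ around $p$.

On the surface cut along the $A_j$, we can write $\im\beta_\tau=d\phi$, where $\phi$ vanishes at a fixed regular point. Near $p$,
\[
\phi=-b_p\log|w|+\phi_p(\tau)+O(|w|).
\]
The function $\phi_p$ is harmonic in $\tau$, being the imaginary part of a regularized integral of $\beta_\tau$ between two holomorphic sections. The jump of $\phi$ across $A_j$ is $\pm\im\int_{B_j}\beta_\tau$, which is also harmonic in $\tau$. Stokes' formula now gives
\begin{equation}\label{eq:lower}
\int_{\Sigma^\epsilon}\zeta\wedge d\phi=-2\pi\sum_pb_p^2\log\epsilon+H_0(\tau)+o(1)\qquad(\epsilon\to0),
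\end{equation}
where
\[
H_0(\tau)=2\pi\sum_pb_p\phi_p(\tau)+\sum_j\pm2\rho(A_j)\im\int_{B_j}\beta_\tau .
\]
The signs depend only on the orientations of the curves, so $H_0$ is harmonic. Comparing \eqref{eq:upper} with \eqref{eq:lower} and letting $\epsilon\to0$, we get $H_0\le U+K'$. The function $H=H_0-K'$ proves Proposition~\ref{prop:energy}. \qed

\begin{thebibliography}{KMS}

\bibitem[BFG]{BFG} A. Boulanger, C. Fougeron, S. Ghazouani, \emph{Cascades in the dynamics of affine interval exchange transformations}, arXiv:1701.02332.

\bibitem[BGT]{BGT} A. Boulanger, S. Ghazouani, G. Tahar, \emph{Closed geodesics in dilation surfaces}, Geom. Topol. 29 (2025), 2217--2250.

\bibitem[DFG]{DFG} E. Duryev, C. Fougeron, S. Ghazouani, \emph{Dilation surfaces and their Veech groups}, J. Mod. Dyn. 14 (2019), 121--151.

\bibitem[EM]{EM} A. Eskin, H. Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems 21 (2001), 443--478.

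\bibitem[Fo]{Fo} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002), 1--103.

\bibitem[Gh1]{Gh1} S. Ghazouani, \emph{Teichm\"uller dynamics, dilation tori and piecewise affine circle homeomorphisms}, arXiv:1803.10129.

\bibitem[Gh2]{Gh2} S. Ghazouani, \emph{Une invitation aux surfaces de dilatation}, S\'emin. Th\'eor. Spectr. G\'eom. 35 (2017--2019), 69--107.

\bibitem[HW]{HW} M. Haberle, J. Wang, \emph{A full study of the dynamics on one-holed dilation tori}, arXiv:2012.04159.

\bibitem[KMS]{KMS} S. Kerckhoff, H. Masur, J. Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986), 293--311.

\bibitem[KV]{KV} K. Khanin, E. Vul, \emph{Circle homeomorphisms with weak discontinuities}, Adv. Soviet Math. 3 (1991), 57--98.

\bibitem[Ko]{Ko} S. Kotani, \emph{Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators}, in Stochastic analysis (Katata/Kyoto, 1982), North-Holland, 1984.

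\bibitem[Li]{Li} I. Liousse, \emph{Dynamique g\'en\'erique des feuilletages transversalement affines des surfaces}, Bull. Soc. Math. France 123 (1995), 493--516.

\bibitem[Ta]{Ta} G. Tahar, \emph{Horizon saddle connections and Morse--Smale dynamics of dilation surfaces}, arXiv:2107.11745.

\end{thebibliography}

\end{document}
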